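# Closed Exact Lagrangians in the Symplectization of a Tight Contact Manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is known that the symplectization of an overtwisted contact manifold contains closed exact Lagrangians, and that the symplectization of a Liouville fillable one does not. We show that such Lagrangians do not detect overtwistedness: they exist, both orientable and non-orientable, over a contact 5-manifold that is weakly fillable and hence tight. They are obtained by stacking a cap on an exact filling of a loose Legendrian sphere. Moreover, one Legendrian surgery makes this manifold overtwisted. Thus Wand's theorem, that Legendrian surgery preserves tightness in dimension three, is false in dimension five.

## 1. Introduction

Closed exact Lagrangians mark a boundary between rigidity and flexibility in symplectic topology. Gromov showed that there are none in $\mathbb R^{2n}$ [Gr]. We look for them in the symplectization $(\mathbb R\times Y,d(e^t\alpha))$ of a closed contact manifold. By Gromov's argument there are none if $Y$ bounds a Liouville domain. At the other extreme is the following generalization of an example of Muller [Mu].

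**Theorem** (Murphy [M2], with [BEM]). *The symplectization of an overtwisted contact manifold of dimension at least five contains a closed exact Lagrangian.*

Dimitroglou Rizell has constructed such tori over overtwisted 3-manifolds [DR2]. Is overtwistedness necessary? This is the case of trivial cobordisms in a problem of Eliashberg, Ganatra and Lazarev [EGL, Problem 2.5]. Tight manifolds can have vanishing contact homology [A], but to our knowledge no tight manifold of any dimension was known to have a closed exact Lagrangian in its symplectization. We give one.

**Theorem 1.1.** *There is a closed, simply connected, weakly fillable, and hence tight, contact 5-manifold $Y$ with the following property. For every closed connected 3-manifold $P$ with $TP\otimes\mathbb C$ trivial, $\mathbb R\times Y$ contains an exact Lagrangian diffeomorphic to $P\#(S^1\times S^2)$.*

One may take for $P$ any orientable 3-manifold, or the non-orientable $S^2$-bundle over $S^1$. Weak fillability is proved in Section 3, and the Lagrangians are built in Section 4.

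Our plan has a parallel in work of Capovilla-Searle and Traynor on Legendrian knots [CT]. They remove a zig-zag by isotopy and surgery, with the help of a second zig-zag. They then stack the resulting cobordisms and use the flexibility of stabilized knots to return to the knot they began with. In their setting a stabilized knot is never fillable, so these moves cannot end at the empty set. We remove a zig-zag by isotopy and two surgeries, with the help of a second Legendrian sphere. In $Y$, these moves do end at a fillable Legendrian.

**Theorem 1.2.** *Every null-homologous loose Legendrian sphere in $Y$ has an exact Lagrangian filling in $\mathbb R\times Y$, diffeomorphic to $S^1\times S^2$ minus a ball.*

By contrast, Casals, Murphy and Presas showed that if the standard Legendrian unknot is loose, then the contact manifold is overtwisted [CMP].

The same example settles a second question. Recall:

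**Theorem** (Wand [W]). *Legendrian surgery on a closed tight contact 3-manifold yields a tight contact manifold.*

As far as we know, it has remained open whether this holds in higher dimensions. We show in Section 5 that it does not.

**Theorem 1.3.** *Legendrian surgery along a single sphere in the tight manifold $Y$ yields an overtwisted contact manifold.*

The manifold $Y$ is the open book with page $T^*S^2$ and monodromy $\tau^{-2}$, where $\tau$ is the Dehn twist. Obstructions to filling left-handed open books were studied by Chiang, Ding and van Koert [CDvK] and by Zhou [Z]. Our weak filling uses Seidel's observation that $\tau^2$ becomes trivial after a non-exact deformation of the symplectic form [S]. The closest precedent we know is the work of Murphy and Siegel [MS], who used that observation to find non-flexible Weinstein domains that become flexible when handles are attached.

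## 2. Background

### 2.1. Contact Manifolds and Legendrian Submanifolds

We use *overtwisted* in the sense of [BEM], and *tight* means not overtwisted. A compact symplectic 6-manifold $(W,\omega)$ is a **weak filling** of its oriented boundary $(Y,\ker\alpha)$ if
$$\alpha\wedge(\omega|_Y+c\,d\alpha)^2>0\qquad\text{for all }c\ge0;$$
see [MNW]. This holds whenever $\omega|_Y$ is sufficiently $C^0$-close to $d\alpha$.

**Lemma 2.1** ([BEM], [MNW]). *A weakly fillable contact 5-manifold is tight.*

Indeed, an overtwisted 5-manifold contains a plastikstufe $D^2\times S^1$, on which every closed 2-form is exact. Such a plastikstufe rules out semipositive weak fillings, and every symplectic 6-manifold is semipositive.

We need two facts about Murphy's **loose** Legendrians [M1].

**Lemma 2.2.**
1. *If a Legendrian arc $\kappa\subset J^1\mathbb R$ has a zig-zag in a ball $B$, then $\kappa\times S^1\subset J^1(\mathbb R\times S^1)$ is loose in every neighborhood of $B\times S^1$.*
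2. *In a simply connected contact 5-manifold, any two null-homologous loose Legendrian spheres are Legendrian isotopic.*

*Proof.* For (1), shrink the zig-zag inside $B$ until the size condition for a loose chart holds.

For (2), both spheres are null-homotopic, so they are smoothly isotopic into a Darboux ball [H]. There is only one formal Legendrian isotopy class of 2-spheres in $\mathbb R^5$, and formally isotopic loose Legendrians are Legendrian isotopic [M1]. ∎

### 2.2. Symplectizations and Lagrangian Cobordisms

A **Lagrangian cobordism from $\Lambda_+$ to $\Lambda_-$** is a properly embedded Lagrangian in $\mathbb R\times Y$ that equals $\mathbb R\times\Lambda_\pm$ for $\pm t\gg0$. It is **exact** if $e^t\alpha$ has a primitive on it that is constant for $t\gg0$ and constant for $t\ll0$. It is a **filling** if $\Lambda_-=\emptyset$, and a **cap** if $\Lambda_+=\emptyset$.

Cobordisms with matching ends can be stacked, and stacking preserves exactness. A Legendrian isotopy gives an exact cobordism diffeomorphic to a product [Ch].

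**Lemma 2.3** (Cobordisms from Surgery, [BST], [DR1]).
1. *Given two disjoint oriented Legendrian surfaces, there is an oriented exact cobordism from a Legendrian connected sum of them to their union. It consists of one 1-handle, attached near an arc joining the surfaces.*
2. *Fix $R>0$ and let $\epsilon>0$ be small. Let $\Lambda_+\subset J^1\mathbb R^2$ have front $z=\pm(\epsilon+|x|^2/2)$. Let $\Lambda_-$ have front $z=\pm h(|x|)$ for $|x|\ge r_0>0$. Here $h$ vanishes at $r_0$, where the front has a semicubical cusp, $h''>0$, and $h(r)=\epsilon+r^2/2$ for $r\ge R$. Then there is a cobordism from $\Lambda_+$ to $\Lambda_-$, consisting of one 2-handle attached along the cusp circle. It is a cylinder away from a neighborhood of the origin whose size tends to $0$ with $R$.*

We will use (2) after a change of coordinates.

**Lemma 2.4.** *Lemma 2.3(2) also holds when $\Lambda_+$ has front $z=\pm(\epsilon-|x|^2/2)$ and*
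$$\Lambda_-=\{(x,y,z)=(se,\ k'(s)e,\ k(s)) : s\in\mathbb R,\ e\in S^1\}.$$
*Here $k$ is a smooth function with $k'<0$ that equals $\epsilon-s^2/2$ for $s\ge R$ and $-\epsilon+s^2/2$ for $s\le -R$.*

*Proof.* The map $(x,y,z)\mapsto(y,-x,z-x\cdot y)$ preserves $dz-y\,dx$. It sends the sheets $z=\pm(\epsilon+|x|^2/2)$ to the sheets $z=\pm(\epsilon-|x|^2/2)$.

On the negative end in Lemma 2.3(2), write $x=re$ and $y=se$. Then $s=\pm h'(r)$ is a global coordinate on the profile curve. The image has $x=se$ and $y=-r(s)e$, so $k'(s)=-r(s)<0$. ∎

**Lemma 2.5.** *A simply connected filling of a link $\Lambda_1\sqcup\Lambda_2$ can be made exact by modifying it near its end.*

*Proof.* The form $e^t\alpha$ has a primitive, which is constant on each of the two ends. Let $\varphi$ be the Reeb flow. Choose $\delta>0$ so that $\varphi_{[-\delta,\delta]}(\Lambda_1)$ is embedded and misses $\Lambda_2$.

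Replace the cylinder over $\Lambda_1$ by $\{(t,\varphi_{m(t)}(x)):x\in\Lambda_1\}$, where $|m|<\delta$ and $m$ has compact support in the cylindrical region. The form $e^t\alpha$ restricts to $e^tm'(t)\,dt$. So the new surface is Lagrangian, and the first constant changes by $-\int e^tm\,dt$. This can be any real number. ∎

**Theorem 2.6** (Eliashberg–Murphy [EM, Theorems 1.1 and 2.2]; see also [EEMS]). *Let $P$ be as in Theorem 1.1. Then some loose Legendrian sphere in the standard $S^5$ has an exact cap in $\mathbb R\times S^5$ diffeomorphic to $P$ minus a ball.*

The projection of the cap to $S^5$ misses a point, which can be chosen outside a loose chart. The cap can therefore be moved into the symplectization of a Darboux ball in any contact 5-manifold.

## 3. Construction of a Weakly Fillable Contact Manifold

Let $S^2$ be the unit round sphere and let $S^1=\mathbb R/2\pi\mathbb Z$. Write $(x,p)\in T^*S^2$ and $(\theta,b)\in T^*S^1$, and identify covectors with vectors. Set
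$$\lambda=p\cdot dx+b\,d\theta,\qquad Y^\circ=\{|p|^2+b^2=1,\ b>-|p|\}.$$
Then $\lambda$ is a contact form on $Y^\circ$. We write $(|p|,b)=(\sin\psi,\cos\psi)$, where $0\le\psi<3\pi/4$.

Let $U$ be the unit cotangent bundle of $S^2$, with canonical form $\alpha_U$ and $2\pi$-periodic geodesic flow $G$. Where $\psi>0$, put
$$v=G_{-\theta}(x,p/|p|)\in U,\qquad w=\sqrt{1+\cot\psi}\;e^{i\theta}\in\mathbb C^*.$$
These coordinates identify $Y^\circ\cap\{\psi>0\}$ with $U\times\mathbb C^*$, and
$$\lambda=\sin\psi\,\bigl(\alpha_U+|w|^2d\theta\bigr).$$
We define
$$Y=Y^\circ\cup(U\times\mathbb C).$$
This is a closed manifold, and $\lambda$ extends to a contact form $\alpha$ on it. Equivalently, $Y$ is Lerman's cut [L] of $\{|p|^2+b^2=1\}$ along $b+|p|\ge0$. The orbits of $b+|p|$ in its zero level are collapsed to points.

The group $\pi_1(Y^\circ)$ is generated by the $\theta$-circle. A meridian of $U\times\{0\}$ represents this generator, so $Y$ is simply connected.

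**Theorem 3.1.** *The manifold $Y$ is weakly fillable, and hence tight.*

*Proof.* We deform the symplectic form so that $|p|$ can be replaced by a smooth Hamiltonian with periodic flow. Let $\sigma$ be the pullback of the area form of $S^2$. For $s>0$ let
$$\omega_s=d\lambda+s\sigma,$$
which is a symplectic form on $T^*S^2\times T^*S^1$.

As in [S], the action of $SO(3)$ is Hamiltonian, with moment map $\mu=x\times p\pm sx$. The function $|\mu|=\sqrt{|p|^2+s^2}$ is smooth everywhere. Its flow rotates each point at unit speed about the axis $\mu$. Hence
$$H_s=b+\sqrt{|p|^2+s^2}$$
generates a circle action. The action is free because it translates $\theta$, and it preserves $|p|^2+b^2$.

Let $W_s$ be the symplectic cut obtained from
$$\{|p|^2+b^2\le1,\ H_s\ge0\}$$
by collapsing the orbits in $\{H_s=0\}$. For small $s$, the hypersurfaces $\{|p|^2+b^2=1\}$ and $\{H_s=0\}$ are transverse. So $W_s$ is a compact symplectic manifold with smooth boundary.

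Near the intersection of these hypersurfaces, $|p|$ is close to $1/\sqrt2$. There $H_s$, $\omega_s$ and the circle action all depend smoothly on $s$, including at $s=0$. The manifolds $\partial W_s$ therefore form a smooth family ending at $Y$, and $\omega_s|_{\partial W_s}$ converges to $d\alpha$. Thus $W_s$ is a weak filling of $Y$ for small $s>0$. Tightness follows from Lemma 2.1. ∎

## 4. Constructions of Exact Lagrangians

We first fill a link of two spheres, one of which has a zig-zag. We then join the two spheres and add a cap.

### 4.1. Rotationally Symmetric Legendrians

For a unit vector $e$ at the north pole, let $\gamma_e$ be the geodesic with initial velocity $e$. Consider the tight contact solid torus
$$N=(S^1\times\mathbb C,\ du+|w|^2d\theta),\qquad \theta=\arg w,$$
and the embedding
$$\Phi:N\times S^1\to U\times\mathbb C\subset Y,\qquad \Phi(u,w,e)=(\dot\gamma_e(u),w).$$
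It pulls $\alpha_U+|w|^2d\theta$ back to $du+|w|^2d\theta$. So $\Phi$ turns a Legendrian knot in $N$ into a Legendrian torus in $Y$. It turns a filling of the knot in $\mathbb R\times N$ into a filling of the torus.

Off the core of $N$ we use coordinates $(q,\theta,\psi)$, where $q=u+\theta$ and $|w|^2=1+\cot\psi$. In these coordinates:

- $\Phi$ is given by $x=\gamma_e(q)$, $p=\sin\psi\,\dot\gamma_e(q)$ and $b=\cos\psi$.
- The contact structure of $N$ is $\ker(\sin\psi\,dq+\cos\psi\,d\theta)$, with $0<\psi<3\pi/4$.
- A front in the $(q,\theta)$-torus has slope $d\theta/dq=-\tan\psi$. The permitted slopes are those that are negative, vertical, or greater than $1$.
- A meridian of $N$ has class $(1,1)$ in this torus.

We now define two Legendrian spheres in $Y^\circ$. Their fronts are graphs in $S^2\times S^1$ of functions of the distance $q\in[0,\pi]$ from the north pole. Fix a small $R>0$.

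Let $g$ be smooth with $g'>0$ on $(0,\pi)$, and with
$$g=q^2/2\ \text{ for } q\le2R,\qquad g=1-(\pi-q)^2/2\ \text{ for } q\ge\pi-2R.$$
Let $\Lambda_g$ be the lift of the front $\theta=g(q)$ with $b>0$. Away from the poles, $p$ points north on $\Lambda_g$.

For the second sphere, begin with a smooth function that has negative derivative on $(0,\pi)$ and equals
$$3-q^2/2\ \text{ for } q\le2R,\qquad 2+(\pi-q)^2/2\ \text{ for } q\ge\pi-2R.$$
Insert a very small sawtooth near $q=\pi/2$. The result is a continuous function $f_0$, with points $q_1<q_2$ such that

- $f_0'<0$ on $(0,q_1)\cup(q_2,\pi)$;
- $f_0'>1$ on $(q_1,q_2)$;
- the graph has vertical semicubical cusps at $q_1$ and $q_2$.

Co-orient the front $\theta=f_0(q)$ by $\sin\psi\,dq+\cos\psi\,d\theta$, where $\tan\psi=-f_0'$. Then $\psi<\pi/2$ on the descending parts, $\psi=\pi/2$ at the cusps, and $\pi/2<\psi<3\pi/4$ on the ascending part. The lift is a Legendrian sphere $\Lambda_{f_0}\subset Y^\circ$, on which $p$ points south away from the poles. The two spheres have different heights at the poles, so they are disjoint.

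**Lemma 4.1.** *The sphere $\Lambda_{f_0}$ is loose in the complement of $\Lambda_g$.*

*Proof.* Let $\phi$ be the longitude, and write $\lambda=a\,dq+p_\phi\,d\phi+b\,d\theta$. With $X=q-\theta$ and $Z=q+\theta$, we have
$$\lambda=\tfrac{a+b}2\,dZ+\tfrac{a-b}2\,dX+p_\phi\,d\phi .$$
So the region $\{a>0,\ a+b>0\}$ near the equator is locally an open subset of $J^1(\mathbb R\times S^1)$. It misses $\Lambda_g$.

Along the graph of $f_0$, the coordinate $X$ increases, then decreases, then increases. The graph is embedded, so the small sawtooth is an ordinary zig-zag in the $(X,Z)$-plane. Apply Lemma 2.2(1). ∎

### 4.2. Removing the Zig-Zag

**Proposition 4.2.** *The link $\Lambda_{f_0}\sqcup\Lambda_g$ has an exact filling in $\mathbb R\times Y$ diffeomorphic to $S^2\times[0,1]$.*

*Proof.* We stretch the zig-zag once around the $\theta$-circle, and then perform a surgery at each pole. What remains is a rotated standard unknot.

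*Step 1: isotopy.* Let $\chi:[0,\pi]\to[0,1]$ be smooth and nondecreasing, with $\chi(0)=0$, $\chi(\pi)=1$, and $\chi'$ supported in $(q_1,q_2)$. For small $\epsilon>0$ and $0\le\nu\le1$, put
$$f_\nu=f_0+\nu\bigl(2\epsilon-3+(2\pi+2-4\epsilon)\chi\bigr).$$
This translates the two descending parts and steepens the ascending part. So $f_\nu$ defines a Legendrian sphere $\Lambda_{f_\nu}\subset Y^\circ$. It is embedded because its front is a graph.

Away from the poles, $\Lambda_{f_\nu}$ misses $\Lambda_g$ because the directions of $p$ are opposite. At the poles,
$$f_\nu(0)-g(0)\in[2\epsilon,3],\qquad f_\nu(\pi)-g(\pi)\in[1,2\pi-2\epsilon].$$
Neither difference is ever a multiple of $2\pi$. We therefore have a Legendrian isotopy of links, ending with
$$f_1(0)=g(0)+2\epsilon,\qquad f_1(\pi)=g(\pi)+2\pi-2\epsilon .$$

*Step 2: surgery.* The region $\{b>0\}$ is $J^1S^2$ with $z=\theta$ taken modulo $2\pi$. Use normal coordinates centered at a pole, and translate in $z$. Near either pole, the link then has front $z=\pm(\epsilon-|x|^2/2)$. At the north pole the sheet with the plus sign is $\Lambda_{f_1}$, and at the south pole it is $\Lambda_g$.

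Apply Lemma 2.4 at both poles. The resulting Legendrian is $\Phi(M\times S^1)$, where $M\subset N$ is the knot with front $\theta=F(q)$. The function $F$ satisfies $F(q+2\pi)=F(q)+2\pi$ and
$$F(q)=f_1(q)\ \text{ on }[R,\pi-R],\qquad F(q)=g(2\pi-q)+2\pi\ \text{ on }[\pi+R,2\pi-R].$$
On $[-R,R]$ and $[\pi-R,\pi+R]$ it is a translate of the function $k$ from Lemma 2.4. In particular $F'<0$ there, so $\psi>0$ all along $M$, and $M$ does lie in $N$.

*Step 3: filling.* The front of $M$ is an embedded curve of class $(1,1)$ with exactly two cusps. Thus $M$ is smoothly isotopic to a meridian of $N$, and it bounds an embedded disk. For a meridian, the framing given by the torus is the Seifert framing. The usual formula for fronts gives
$$tb(M)=\text{writhe}-\tfrac12\#\{\text{cusps}\}=-1.$$

By Eliashberg and Fraser [EF], a topologically trivial knot with $tb=-1$ in a tight contact 3-manifold is the standard Legendrian unknot. So $M$ is filled by a Lagrangian disk $\Delta\subset\mathbb R\times N$, and $\Phi(M\times S^1)$ is filled by $\Delta\times S^1$.

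Stack the cobordisms from Steps 2 and 1 on top of this solid torus. This attaches two 2-handles along parallel circles $\{\mathrm{pt}\}\times S^1$, so the result is $S^2\times[0,1]$. It is simply connected, and Lemma 2.5 makes it exact. ∎

### 4.3. Closed Exact Lagrangians

*Proof of Theorem 1.2.* Orient $\Lambda_{f_0}\sqcup\Lambda_g$ as the boundary of the filling in Proposition 4.2. Apply Lemma 2.3(1) along an arc that avoids a loose chart given by Lemma 4.1. The connected sum is a loose sphere $\Lambda$.

Stacking gives an exact filling of $\Lambda$. It is obtained from $S^2\times[0,1]$ by adding an orientable 1-handle that joins the two boundary components, so it is $S^1\times S^2$ minus a ball. In particular, $\Lambda$ is null-homologous.

By Lemma 2.2(2), every null-homologous loose sphere is Legendrian isotopic to $\Lambda$. Stacking the cobordism of that isotopy gives the required filling. ∎

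*Proof of Theorem 1.1.* By Section 3, $Y$ is closed, simply connected and weakly fillable. Place the cap from Theorem 2.6 over a Darboux ball in $Y$. Its negative end is a null-homologous loose sphere, which has an exact filling by Theorem 1.2. The union of the cap and the filling is a closed exact Lagrangian diffeomorphic to $P\#(S^1\times S^2)$. ∎

## 5. Obstructions to Fillings, and Legendrian Surgery

The following standard consequence of Theorem 1.1 will fix the sign of the monodromy of $Y$.

**Corollary 5.1.** *The manifold $Y$ has no Liouville filling.*

*Proof.* Otherwise a closed exact $L\subset\mathbb R\times Y$ would lie in a completed Liouville domain. Translation in $t$ moves $L$ off itself through exact Lagrangians, and hence by a Hamiltonian isotopy. This is impossible for a closed exact Lagrangian in such a manifold [Gr]. ∎

**Lemma 5.2.** *The manifold $Y$ is supported by the open book with page $T^*S^2$ and monodromy $\tau^{-2}$. The Legendrian sphere $S=\{p=0,\ \theta=0\}$ is the zero section of a page.*

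*Proof.* Choose a smooth nondecreasing function $\eta$ on $[0,\infty)$ that vanishes near $0$ and satisfies $\eta(a)=a$ for $a\ge1/2$. Since $1-\eta+a\eta'>0$, the hypersurface $\{b=1-\eta(|p|)\}$ meets each ray of the cone $\{b>-|p|\}$ once, transversally. This identifies $Y^\circ$ with
$$\bigl(T^*S^2\times S^1,\ \ p\cdot dx+(1-\eta(|p|))\,d\theta\bigr).$$
For $|p|\ge1/2$, this form is $|w|^{-2}\alpha_U+d\theta$. Thus $\theta$ defines a supporting open book with binding $U\times\{0\}$ and page $T^*S^2$; see [Gi].

The Reeb field is a positive multiple of $\partial_\theta+\eta'(|p|)\,\mathcal G$, where $\mathcal G$ generates the unit speed geodesic flow. Near the binding, this vector field is the rotation of $w$. The first return map is the geodesic flow for time $2\pi\eta'(|p|)$. This time is $0$ near the zero section and $2\pi$ outside a compact set, so the map is a standard model for $\tau^{\pm2}$ [S].

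The open book with monodromy $\tau^{2}$ is Stein fillable. By Corollary 5.1, the monodromy is $\tau^{-2}$. ∎

*Proof of Theorem 1.3.* Legendrian surgery along a sphere that is Lagrangian in a page composes the monodromy with the right-handed Dehn twist along that sphere [vK]. Surgery along $S$ therefore gives the open book with page $T^*S^2$ and monodromy $\tau^{-1}$. This is the negative stabilization of the trivial open book of $S^5$, and negative stabilizations are overtwisted [CMP, Theorem 1.1]. ∎

**Remark 5.3.** The form $\omega_s$ has area $\pm4\pi s\ne0$ on $S$. This is why the weak filling does not extend over the surgery handle. It also explains why the Lagrangians of Theorem 1.1 can coexist with a weak filling: each contains a sphere homologous to $S$, so none is isotopic to a Lagrangian for $\omega_s$.

## 6. Additional Questions

Our results concern dimension five. The weak filling relies on the area form of $S^2$, which has no counterpart on higher-dimensional spheres.

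**Question 6.1.** Do Theorems 1.1 and 1.3 have analogues in every odd dimension greater than five?

All of our Lagrangians have non-zero second Betti number, and Remark 5.3 suggests that this is essential.

**Question 6.2.** If the symplectization of a contact manifold contains a Lagrangian sphere, must the manifold be overtwisted?

Finally, a non-orientable surface carries no real 2-dimensional cohomology. The mechanism of Remark 5.3 is therefore unavailable for the surfaces constructed in [CT].

**Question 6.3.** Is there a tight contact 3-manifold whose symplectization contains a closed, exact, non-orientable Lagrangian surface?
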